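\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Prescribed poles for zeta functions\\ of negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct closed negatively curved surfaces of entropy one whose Ruelle zeta function has, in a given compact part of the strip $0<\re s<1$, exactly a prescribed set of poles with prescribed orders. Symmetry under complex conjugation is the only restriction.
\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented surface with a $C^\infty$ metric of negative curvature, scaled so that its geodesic flow has topological entropy one. The Ruelle zeta function of $M$ is the product
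\begin{equation}
\zeta(s)=\prod_\gamma\bigl(1-e^{-s\ell(\gamma)}\bigr)^{-1},\qquad \re s>1,
\end{equation}
over the primitive oriented closed geodesics, $\ell(\gamma)$ being the length. It extends meromorphically to the plane \cite{GLP,DZ16}. Its only pole on the line $\re s=1$ is a simple one at $s=1$ \cite{PP}. At $s=0$ it has a pole whose order is minus the Euler characteristic, and it has no zeros with $\re s>0$ \cite{DZ17}. The poles in the critical strip
\[
\mathcal S=\{0<\re s<1\}
\]
govern the error term in the prime geodesic theorem. Where can they lie?

In constant curvature the answer is very restrictive. By Selberg's trace formula these poles are the numbers $s\in\mathcal S$ for which $s(1-s)$ is an eigenvalue of the Laplacian. They are therefore real or on the line $\re s=\frac12$, and they are symmetric under $s\mapsto1-s$. In variable curvature each surface has a strip along $\re s=1$, of a width depending on the metric, with no pole but $s=1$ \cite{Dol,PS}. Faure and Tsujii \cite{FT} locate the high-lying zeros of a weighted variant of $\zeta$. Neither result decides which configurations can occur in a given bounded region.

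More is known in other settings. Colin de Verdi\`ere \cite{CdV} prescribed finite parts of Laplace spectra, and J\'ez\'equel \cite{Je20} prescribed the resonances of a horseshoe with a freely chosen weight. Expanding circle maps with non-trivial resonances are constructed in \cite{KR,SBJ,Je26}. Zeta functions of degenerating hyperbolic surfaces of infinite area approach those of graphs \cite{LMPT}. For the geodesic flow of a closed surface there is no weight to choose, and the flow is reversible and of contact type. To our knowledge the inverse problem has not been solved in this case. Its answer is that no part of Selberg's picture survives in a bounded region.

\begin{theo}\label{theo:main}
Let $\mathcal C\subset\mathcal S$ be compact, and let $P\not\equiv0$ be a real polynomial all of whose roots lie in $\mathcal S$. There is a closed oriented surface with a $C^\infty$ metric of negative curvature and entropy one for which $P\zeta$ is holomorphic and nowhere zero in a neighbourhood of $\mathcal C$. Such a surface exists in every sufficiently large odd genus.
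\end{theo}

Since $\zeta$ is real on the real axis and has no zeros in $\mathcal S$, this describes all the divisors that $\zeta$ can have on $\mathcal C$. For instance, $P=1$ removes every pole from $\mathcal C$, however long a piece of the line $\re s=\frac12$ it contains. One may also have nothing in $\mathcal C$ but two poles of order ten at $0.99\pm i$. The theorem makes no claim outside $\mathcal C$, and the genus and the pinching of our examples depend on $\mathcal C$ and $P$.

The construction uses a two-step technique applied by Keller and Rugh \cite{KR} to circle maps: (1) the spectrum is read off from a singular model with an explicit Markov structure, and (2) the model is smoothed by a convolution. Our model is glued from hyperbolic triangles and has a single vertex, of very large cone angle. A geodesic that arrives at the vertex may leave along almost any edge. The poles are therefore essentially the zeros of a sum over the edges, whose lengths are at our disposal. Most of the work goes into showing that this remains true after smoothing, far to the left of the line of convergence. We do so with a Mayer expansion, as in statistical mechanics \cite{Rue}. The coding by saddle connections is the one used for translation surfaces in \cite{CP}, and cone points are rounded off in the manner of \cite{GT}.

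\section{Cone surfaces}\label{sec:cone}

Fix $c\in(0,1)$ such that, in every hyperbolic triangle with side lengths in $[1,1+c]$, each vertex is at distance at least $(1+c)/2$ from the opposite side. This is possible because the altitude of the equilateral triangle of side $1$ exceeds $1/2$. The angles of these triangles are bounded below by some $\alpha>0$. In this section and the next, $C$ denotes absolute constants.

Present the surface of genus $g$ as the usual $4g$-gon with sides identified, and draw all diagonals from one corner. This gives a triangulation with $4g-2$ triangles, $6g-3$ edges and one vertex $o$. Give each edge a length in $[1,1+c]$, and realize the triangles in curvature $-1$. We call the result a \emph{cone surface} $S$. Near $o$ its metric is
\[
dr^2+(\kappa\sinh r)^2\,d\theta^2,\qquad \theta\in\mathbb R/2\pi\mathbb Z ,
\]
where $2\pi\kappa$ is the cone angle. We always take $g$ so large that $\kappa\ge4$. The universal cover $(\widetilde S,d)$ is then a CAT$(-1)$ space, and each non-trivial free homotopy class contains exactly one closed geodesic \cite[Chapters II.4--II.6]{BH}.

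A \emph{saddle connection} is an oriented geodesic segment from $o$ to $o$ which avoids $o$ in between. We regard the saddle connections $a$ as letters, of length $\ell(a)$. Let $\angle(a,b)$ be the distance, in the circle of directions at $o$, between the direction from which $a$ arrives and the direction in which $b$ leaves. The junction $ab$ is called \emph{admissible} if $\angle(a,b)\ge\pi$, and \emph{sharp} if $\angle(a,b)\ge4\pi$. A word is admissible if all its junctions are, which means that it describes a geodesic. The closed geodesics through $o$ correspond to the admissible cyclic words.

\begin{lemma}\label{lem:count}
Every saddle connection has length at least $1$, and those of length less than $1+c$ are oriented edges. There is an absolute constant $\sigma_*>1$ such that, for $\sigma\ge\sigma_*$ and $\mu(a)=e^{-(\sigma-1)\ell(a)}$,
\begin{gather}
W:=\sum_a\mu(a)\le Cg\,e^{-\sigma},\qquad
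\sum_{\ell(a)\ge1+c}\mu(a)\le Cg\,e^{-(1+c)\sigma},\label{eq:W}\\
\rho:=\sup_b\sum_{a:\ ab\text{ not sharp}}\mu(a)\le Ce^{-\sigma}\le\tfrac14 .\label{eq:rho}
\end{gather}
The sum of $e^{-(\sigma-1)\ell(\gamma)}$ over all closed geodesics that avoid $o$, primitive or not, is at most $Cg$.
\end{lemma}

\begin{proof}
A saddle connection which is not an edge begins by crossing a triangle from a vertex to the opposite side, and ends with another such crossing in reverse. Its length is thus at least $1+c$.

A geodesic arc avoiding $o$ cuts off one corner of each triangle that it crosses, to its left or to its right. Develop these triangles in the hyperbolic plane. Consecutive turns to the same side go round the same vertex, at which the arc subtends an angle less than $\pi$. So there are at most $\pi/\alpha$ of them in a row. At a change of side the arc joins two disjoint sides of a quadrilateral made of two triangles, and this takes a length bounded below. Hence an arc of length $L$ makes at most $C(1+L)$ turns.

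A saddle connection starting inside a given corner is determined by its sequence of turns. So at most $Ce^{CL}$ saddle connections of length at most $L$ start in that corner or along its sides. For $\sigma_*$ large and $L\in\{1,1+c\}$, those of length at least $L$ have total $\mu$-weight at most $Ce^{-\sigma L}$. There are fewer than $12g$ corners, which gives \eqref{eq:W}. If $ab$ is not sharp, the reverse of $a$ starts in one of at most $8\pi/\alpha+2$ corners determined by $b$, which gives \eqref{eq:rho}. Finally, a closed geodesic avoiding $o$ is determined by one edge crossing and its sequence of turns, since these fix its homotopy class. So at most $Cg\,e^{CL}$ of them have length at most $L$.
\end{proof}

We also need the following form of the stability of quasi-geodesics.

\begin{lemma}\label{lem:track}
For every $\eta>0$ there is $\delta>0$ with the following property. If a continuous path $\xi$ in a CAT$(-1)$ space satisfies
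\[
\bigl|\,d(\xi(u),\xi(u'))-|u-u'|\,\bigr|\le\delta\,(1+|u-u'|)
\]
for all $u,u'$, then it is at Hausdorff distance at most $\eta$ from the geodesic $\Gamma$ joining its endpoints.
\end{lemma}

\begin{proof}
For $\delta\le\frac12$ the path is a quasi-geodesic with fixed constants, so it stays within distance $C$ of $\Gamma$ \cite[Theorem III.H.1.7]{BH}. Fix $L\ge1$. Given $u$, put $p_\pm=\xi(u\pm L)$, taking the endpoint of $\xi$ instead if $u\pm L$ is out of range. The triangle inequality for $p_-,\xi(u),p_+$ is an equality up to $C\delta L$. By Euclidean comparison, $\xi(u)$ is within $CL\sqrt\delta$ of a point $q\in[p_-,p_+]$.

For small $\delta$, each of $p_\pm$ either lies on $\Gamma$, or is within $C$ of $\Gamma$ and at distance at least $L/2$ from $q$. Cut the quadrilateral formed by $p_\pm$ and their projections to $\Gamma$ into two triangles. Hyperbolic comparison gives $d(q,\Gamma)\le Ce^{-L/2}$. Choosing first $L$ and then $\delta$, we find that $\xi$ stays within $\eta$ of $\Gamma$. The nearest point projection maps $\xi$ onto $\Gamma$, by continuity, so $\Gamma$ also stays within $\eta$ of $\xi$.
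\end{proof}

\section{Smoothing}\label{sec:smooth}

Let $\eps>0$ be small. The functions $f_0(r)=\kappa\sinh r$ and $f_1(r)=\sinh(r+\eps)$ both solve $f''=f$. Since $\kappa\ge4$, their graphs cross exactly once, at a point of $(0,\eps/2)$. Take a smooth even kernel $\varphi\ge0$ supported in $[-\eps/2,\eps/2]$ with $\int\varphi(r)\cosh r\,dr=1$. Convolution with $\varphi$ fixes $f_0$ and $f_1$. Hence
\[
f=\varphi*\max(f_0,f_1)
\]
satisfies $f''\ge f$ and $f\ge f_1$. It equals $f_1$ for $r\le-\eps/2$ and $f_0$ for $r\ge\eps$.

Replace the disc $\{0\le r\le\eps\}$ of $S$ by the disc $\{-\eps\le r\le\eps\}$ with the metric $dr^2+f(r)^2d\theta^2$. The new disc has curvature $-f''/f$, so we obtain a $C^\infty$ Riemannian surface $S_\eps$ of curvature $K\le-1$. We identify $S_\eps$ with $S$ by a radial homeomorphism between the two discs. Write $d_\eps$ for the new distance on $\widetilde S$, and $\ell_\eps(\gamma)$ for the length of the closed geodesic of $S_\eps$ homotopic to $\gamma$. For a homomorphism $\chi:\pi_1(S,o)\to\{\pm1\}$ put
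\[
\zeta_\chi(s)=\prod_\gamma\bigl(1-\chi(\gamma)e^{-s\ell_\eps(\gamma)}\bigr)^{-1},
\]
where $\gamma$ runs over the primitive oriented closed geodesics.

\begin{prop}\label{prop:main}
There is an absolute constant $C_0>\sigma_*$ such that the following holds. Let $T>\log g+C_0$ and $U=\{\re s>\sigma_*,\ |s|<T\}$, and let $\eps$ be small enough in terms of $g$ and $T$ only. Then the product $\zeta_\chi$ converges absolutely for $\re s\ge\log g+C_0$, and it continues to $U$ as
\[
\zeta_\chi=\frac{e^{H_\chi}}{1-F_\chi}.
\]
Here $F_\chi$ and $H_\chi$ are holomorphic in $U$ and real on the real axis, $|H_\chi|\le Cg$, and
\begin{equation}\label{eq:F}
\Bigl|F_\chi(s)-\sum_{\ell(a)<1+c}\chi(a)e^{-s\ell(a)}\Bigr|\le Cg\,e^{-(1+c)\re s}.
\end{equation}
Moreover $|F_\chi(s)|<1$ if $s\in U$ and $\re s\ge\log g+C_0$.
\end{prop}

Two estimates prepare the proof. The first compares the two distances.

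\begin{lemma}\label{lem:dist}
For all $x,y\in\widetilde S$ we have $|d_\eps(x,y)-d(x,y)|\le C\eps\,(1+d(x,y))$. In particular $|\ell_\eps(\gamma)-\ell(\gamma)|\le C\eps\,\ell(\gamma)$.
\end{lemma}

\begin{proof}
The metrics agree outside the lifts of the modified disc. In both metrics these lifts are convex, have diameter at most $4\eps$, and are at least $\frac12$ apart. A geodesic of length $L$ for one metric meets at most $1+2L$ of them. Replacing each passage by a path of length at most $4\eps$ for the other metric proves the first claim. The second follows since $\ell(\gamma)=\lim_k d(x,\gamma^kx)/k$, and likewise for $\ell_\eps$.
\end{proof}

Lift an admissible word $w=a_1\dots a_n$ to a $d$-geodesic, with successive vertices $v_0,\dots,v_n$, and write $\ell(w)$ for its length. Put $\lambda(a_1)=d_\eps(v_0,v_1)$ and, for $n\ge2$,
\[
\phi(w)=d_\eps(v_0,v_n)-d_\eps(v_1,v_n)-d_\eps(v_0,v_{n-1})+d_\eps(v_1,v_{n-1}).
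\]
By telescoping,
\begin{equation}\label{eq:tele}
d_\eps(v_0,v_n)=\sum_i\lambda(a_i)+\sum_{1\le i<j\le n}\phi(a_i\dots a_j).
\end{equation}
The expression defining $\phi$ vanishes if $d_\eps$ is replaced by $d$. So Lemma~\ref{lem:dist} gives
\begin{equation}\label{eq:crude}
|\lambda(a)-\ell(a)|\le C\eps\,\ell(a),\qquad |\phi(w)|\le C\eps\,\ell(w).
\end{equation}
The second estimate says that a smoothed geodesic forgets almost all of its past at each sharp junction.

\begin{lemma}\label{lem:memory}
Let $\eps$ be smaller than an absolute constant. If $w=a_1\dots a_n$, $n\ge2$, is admissible and has $N$ sharp junctions, then
\[
|\phi(w)|\le C\,\eps^{1/10}\,\eps^{N/5}\,\bigl(\ell(a_1)+\ell(a_n)\bigr)\,e^{-n/20}.
\]
\end{lemma}

\begin{proof}
For $n=2$ this follows from \eqref{eq:crude}. Let $n\ge3$ and $\ell^\circ=\ell(a_2\dots a_{n-1})\ge n-2$. Let $N^\circ\ge N-2$ be the number of sharp junctions among the vertices $v_2,\dots,v_{n-2}$.

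Let $x(u)$ and $y(u')$ be the unit speed $d_\eps$-geodesics from $v_1$ to $v_0$ and from $v_{n-1}$ to $v_n$. Fix a small absolute constant $\eta$. By Lemmas~\ref{lem:track} and~\ref{lem:dist}, $x(u)$ and $y(u')$ are within $\eta$ of points $x'$ and $y'$ on the first and last letters of $w$. The $d_\eps$-geodesic $\xi$ from $x(u)$ to $y(u')$ is then at Hausdorff distance at most $2\eta$ from the $d$-geodesic $[x',y']$, which runs along $w$. The length $L$ of $\xi$ satisfies $L\ge(\ell^\circ+u+u')/4$.

Let $J$ solve $J''=-KJ$ along $\xi$, with $J(0)=0$ and $J'(0)=1$. The mixed derivative of the distance is at most $1/J(L)$ in absolute value, so
\begin{equation}\label{eq:jacobi}
|\phi(w)|=\Bigl|\iint\partial_u\partial_{u'}d_\eps\bigl(x(u),y(u')\bigr)\,du\,du'\Bigr|\le\iint\frac{du\,du'}{J(L)}.
\end{equation}
The function $J$ is increasing and convex, and $J(L)\ge\sinh L$.

Consider one of the $N^\circ$ sharp vertices, and the rotationally symmetric ball $B=\{r\le\frac13\}$ around it. The geodesic $\xi$ crosses $B$ once and passes within $2\eta$ of the centre. Its entry and exit points are within $4\eta$ of the two points where $[x',y']$ meets $\partial B$. They cannot be close to the same one, since the chord between them has length at least $\frac12$. For small $\eta$ it follows that $\theta$ varies by at least $3\pi/\kappa$ along the chord.

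Let $r_0$ be the minimum of $r$ on the chord. If the chord avoids the centre, Clairaut's relation and the convexity of $f$ bound the variation of $\theta$ by
\[
2\int_{r_0}^{1/3}\frac{f(r_0)\,dr}{f\sqrt{f^2-f(r_0)^2}}\le\frac{\pi}{f'(r_0)} .
\]
Hence $f'(r_0)\le\kappa/3$. This also holds for a chord through the centre, where $f'=1$. Since $f'\ge\kappa$ for $r\ge\eps$, we have $r_0<\eps$, and the integral of $|K|$ over the part of $\xi$ in $\{r\le\eps\}$ is at least
\[
\int_{r_0}^{\eps}\frac{f''}{f}\,dr\ge\frac{f'(\eps)-f'(r_0)}{f(\eps)}\ge\frac{2}{3\sinh\eps}\ge\frac1{2\eps}.
\]
When $\xi$ leaves this small disc, $J'$ is therefore at least $1/(2\eps)$ times the value of $J$ at the entry to $B$. The geodesic remains in $B$ for a further time $\frac14$. So crossing $B$ multiplies $J$ by at least $1/(8\eps)$.

The balls are disjoint and at distance at least $\frac12$ from $x(u)$, so $J(L)\ge\frac14(8\eps)^{-N^\circ}$. We take the geometric mean of our two bounds for $J(L)$ and insert it in \eqref{eq:jacobi}. This gives
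\[
|\phi(w)|\le C(8\eps)^{N^\circ/2}e^{-\ell^\circ/8}.
\]
The geometric mean of this and \eqref{eq:crude} is $C\eps^{1/2}(8\eps)^{N^\circ/4}\ell(w)^{1/2}e^{-\ell^\circ/16}$. It remains to note that $(8\eps)^{1/4}\le\eps^{1/5}$, that $\frac12+\frac{N^\circ}5\ge\frac1{10}+\frac N5$, and that $\ell(w)^{1/2}\le(\ell(a_1)+\ell(a_n))(1+\ell^\circ)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $s\in U$ and $\sigma=\re s$, and use $\mu,W,\rho$ from Lemma~\ref{lem:count}. We may assume that $CT\eps\le\frac12$ for the constants in Lemma~\ref{lem:dist} and \eqref{eq:crude}. The closed geodesics of $S$ that avoid $o$ then contribute to $\log\zeta_\chi$ an absolutely convergent series, bounded by $Cg$ in $U$. The remaining ones contribute
\begin{equation}\label{eq:log}
\sum_{n\ge1}\frac1n\sum_{w=a_1\dots a_n}Z(w),
\end{equation}
where $Z(w)=\chi(w)e^{-s\ell_\eps(w)}$ if $w$ is admissible as a cyclic word, and $Z(w)=0$ otherwise.

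Put $m(a)=\chi(a)e^{-s\lambda(a)}$, so that $|m(a)|\le e^{-(\sigma-1/2)\ell(a)}$. For a word $b$ of at least two letters, put
\[
\psi(b)=\begin{cases}
e^{-s\phi(b)}-1&\text{if $b$ is admissible},\\
-1&\text{if $b$ is not admissible and has two letters},\\
0&\text{otherwise}.
\end{cases}
\]
Extend $w$ periodically, and write $w_I=a_i\dots a_j$ for an interval $I=[i,j]$ with $1\le i\le n$ and $j>i$. If $w$ is cyclically admissible, apply \eqref{eq:tele} to $w^k$, divide by $k$ and let $k\to\infty$, which Lemma~\ref{lem:memory} justifies. This gives the first equality in
\begin{equation}\label{eq:mayer}
Z(w)=\prod_{i=1}^n m(a_i)\prod_I\bigl(1+\psi(w_I)\bigr)
=\sum_{\mathcal F}\ \prod_{i=1}^n m(a_i)\prod_{I\in\mathcal F}\psi(w_I).
\end{equation}
For other $w$ it holds because one factor vanishes. The sum is over finite families $\mathcal F$ of intervals.

Say that $\mathcal F$ \emph{covers} a junction of the cyclic word if the junction lies, modulo $n$, in some $I\in\mathcal F$. Let $E(w)$ be the part of the sum \eqref{eq:mayer} in which all $n$ junctions are covered. For a non-cyclic word $b$, let $\beta(b)$ be the analogous sum over the families of subintervals which cover all junctions of $b$. Thus $\beta(a)=m(a)$ for a single letter. Define
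\[
F_\chi(s)=\sum_b\beta(b),\qquad E_\chi(s)=\sum_{n\ge1}\frac1n\sum_{w=a_1\dots a_n}E(w).
\]

We show that these series converge absolutely, term by term, throughout $U$. Put $\vartheta=\eps^{1/5}$. For an admissible $w_I$ with $N_I$ sharp junctions, let $y_I=|s\phi(w_I)|\vartheta^{-N_I}$. By convexity,
\[
|\psi(w_I)|\le\vartheta^{N_I}(e^{y_I}-1).
\]
By Lemma~\ref{lem:memory}, $\sum_Iy_I\le CT\eps^{1/10}\ell(w)\le\ell(w)/2$ for small $\eps$. In a non-zero term of $E(w)$, each non-admissible junction is covered by its own two-letter interval and by no other. Each sharp junction is covered by an admissible interval, and so supplies a factor $\vartheta$. The absolute values of the terms of $E(w)$ therefore add up to at most
\[
\vartheta^{N}\,e^{\ell(w)/2}\prod_i|m(a_i)|\le\vartheta^{N}\prod_i\mu(a_i),
\]
where $N$ is the number of sharp junctions of $w$. The same bound holds for $\beta$.

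Now sum over the letters one at a time, from left to right. Each junction contributes a factor at most $\rho+\vartheta W$, which is at most $\frac12$ for small $\eps$, and the last letter contributes $W$. For cyclic words we simply ignore the closing junction. Thus, even with absolute values on all terms,
\begin{equation}\label{eq:sums}
\sum_{b\text{ not a letter}}|\beta(b)|\le2W(\rho+\vartheta W),\qquad |E_\chi|\le2W .
\end{equation}
These bounds are uniform in $U$, so $F_\chi$ and $E_\chi$ are holomorphic there. By \eqref{eq:crude}, replacing $\lambda(a)$ by $\ell(a)$ changes $\sum_am(a)$ by at most $CT\eps W$. Together with \eqref{eq:W}, \eqref{eq:rho} and \eqref{eq:sums}, this proves \eqref{eq:F} for small $\eps$.

Choose $C_0$ so that $W\le\frac12$ for $\sigma\ge\log g+C_0$. For such $\sigma$ the absolute values of all terms of $F_\chi$ add up to less than $1$. A term of \eqref{eq:mayer} with $k\ge1$ uncovered junctions factorizes into $k$ blocks when we cut at these junctions. Marking one of the $k$ cuts amounts to giving its position, in one of $n$ ways, and an ordered list of $k$ blocks. Hence these terms contribute $F_\chi^k/k$ to \eqref{eq:log}. So \eqref{eq:log} converges absolutely and equals $E_\chi-\log(1-F_\chi)$. We let $H_\chi$ be the sum of $E_\chi$ and the contribution of the geodesics that avoid $o$.
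\end{proof}

\section{A piecewise hyperbolic example}\label{sec:example}

We may assume that $P(z)=\prod_{i=1}^d(z-z_i)$. Choose an open rectangle
\[
\Omega=\{\delta<\re z<1-\delta,\ |\im z|<Y\},\qquad\delta>0,
\]
which contains $\mathcal C$ and all the $z_i$. Fix $0<\Delta<\pi/Y$. Then $x=e^{-\Delta z}$ is a holomorphic coordinate on a neighbourhood of $\overline\Omega$. Define real numbers $q_k$ and positive numbers $p_k^\pm$ by
\[
\prod_{i=1}^d\bigl(x-e^{-\Delta z_i}\bigr)=\sum_{k=0}^dq_kx^k,\qquad p_k^\pm=\frac{B\pm q_k}4,
\]
where $B>\max_k|q_k|$ is fixed. For a parameter $t=(t_0,\dots,t_{d-1})\in[-1,1]^d$ put $t_d=0$ and
\[
\tau_k^+=1+k\Delta+t_k,\qquad\tau_k^-=1+k\Delta .
\]

Let $\chi$ be the character which equals $-1$ on every side of the $4g$-gon. It is well defined because the surface relation is a product of commutators. The diagonals have alternating signs, so there are at least $g$ edges of each sign. Let $g$ be large, and define $h$ by
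\[
g=\Bigl(1+\sum_k(p_k^++p_k^-)\Bigr)e^h .
\]
For each $k$ and each sign $\pm$, select $\lceil p_k^\pm e^h\rceil$ edges on which $\chi=\pm1$, all selections being disjoint and independent of $t$. Give these edges the length $1+\tau_k^\pm/h$. Give all other edges the length $1+c$.

This defines a cone surface for each $t$. We apply Proposition~\ref{prop:main} to $\chi$ and to the trivial character $\one$, with $T=2(Y+2)h$ and with one $\eps=\eps(g)$ for all $t$. Let $M_t$ be the smoothed surface and $h_t$ its entropy. The sums over the selected edges lead to the functions
\[
G_{\one,t}(z)=2\sum_k\bigl(p_k^+e^{-z\tau_k^+}+p_k^-e^{-z\tau_k^-}\bigr),\qquad
G_{\chi,t}(z)=2\sum_k\bigl(p_k^+e^{-z\tau_k^+}-p_k^-e^{-z\tau_k^-}\bigr).
\]

\begin{lemma}\label{lem:limit}
As $g\to\infty$ we have $h_t/h\to1$ and, for $\nu\in\{\one,\chi\}$,
\[
e^{h_tz-h}\bigl(F_\nu(h_tz)-1\bigr)\longrightarrow G_{\nu,t}(z),
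\]
uniformly in $t$ and in $z$ near $\overline\Omega$.
\end{lemma}

\begin{proof}
The saddle connections shorter than $1+c$ are the selected edges, with their two orientations. By \eqref{eq:F},
\[
e^{h(z-1)}F_\nu(hz)=G_{\nu,t}(z)+O(e^{-h})+O(e^{-ch\re z})
\]
on compact subsets of $\mathcal S\cap\{|\im z|<Y+1\}$. Also $e^{h(z-1)}\to0$ there. So it is enough to prove that $h_t/h\to1$.

The entropy is the abscissa of convergence of $\zeta_\one$, so $h_t\le\log g+C_0=h+O(1)$. For fixed $z\in(0,1)$ we have $F_\one(hz)\to+\infty$, whereas $F_\one(\log g+C_0)<1$. For large $g$ the function $\zeta_\one$ thus has a real pole to the right of $hz$, and $h_t\ge hz$.
\end{proof}

At $t=0$,
\[
G_{\one,0}(z)=Be^{-z}(1+x+\dots+x^d),\qquad G_{\chi,0}(z)=e^{-z}\prod_{i=1}^d\bigl(x-e^{-\Delta z_i}\bigr).
\]
The first function has no zero in $\overline\Omega$, since $|x|<1$ there. The zeros of the second in $\overline\Omega$ are exactly the roots of $P$, with their multiplicities. For $t$ in a small closed ball around $0$, therefore, $G_{\one,t}$ has no zero in $\overline\Omega$, and $G_{\chi,t}$ has $d$ zeros in $\Omega$ and none on its boundary. Let $\Pi_t$ be the monic polynomial with these zeros. It is real, and it depends smoothly on $t$ by the argument principle.

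\begin{lemma}\label{lem:open}
The map $t\mapsto\Pi_t$ is a local diffeomorphism at $t=0$ into the space of monic real polynomials of degree $d$, and $\Pi_0=P$.
\end{lemma}

\begin{proof}
Write $G_{\chi,t}=\Pi_tV_t$ with $V_t$ holomorphic in $\Omega$. Suppose that the derivative of $\Pi_t$ at $0$ vanishes in a direction $\dot t$. The corresponding derivative of $G_{\chi,t}$, which is
\[
-2ze^{-z}\sum_{k<d}p_k^+\dot t_k\,x^k ,
\]
is then divisible by $P$. The sum is a polynomial in $x$ of degree less than $d$ with $d$ zeros, counted with multiplicity. Hence $\dot t=0$. Both spaces have dimension $d$.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}

Let $t$ range over the ball of the previous section and let $g$ be large. By Proposition~\ref{prop:main}, Lemma~\ref{lem:limit} and Rouch\'e's theorem, the function $z\mapsto\zeta_\one(h_tz)$ of $M_t$ has neither zeros nor poles in $\overline\Omega$. The function $z\mapsto\zeta_\chi(h_tz)$ has no zeros there, exactly $d$ poles in $\Omega$, and none on the boundary. Let $\Pi^g_t$ be the monic real polynomial whose roots are these poles. Then $\Pi^g_t\to\Pi_t$ as $g\to\infty$, uniformly in $t$. We want to choose $t$ so that $\Pi_t^g=P$ exactly. If $d=0$ there is nothing to choose.

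We first check that $\Pi^g_t$ is continuous in $t$ for fixed $g$. Some care is needed, because the set of saddle connections, and with it $F_\chi$, may jump. Map the triangles of $M_t$ to those of $M_{t'}$ by homeomorphisms which, near the vertex, preserve $r$ and are affine in $\theta$ in each corner. They can be chosen bi-Lipschitz with constants tending to $1$ as $t'\to t$. So the ratios of the lengths of corresponding closed geodesics tend to $1$ uniformly. It follows that $h_t$ is continuous in $t$, and that so is $1/\zeta_\chi(s)$ for $\re s>\log g+C_0$. The functions $1/\zeta_\chi=e^{-H_\chi}(1-F_\chi)$ are holomorphic in $U$ and bounded uniformly in $t$. By Vitali's theorem they depend continuously on $t$, locally uniformly in $U$. The argument principle now gives the continuity of $\Pi_t^g$.

By Lemma~\ref{lem:open} there are a closed ball $\mathcal B$ of monic real polynomials, centred at $P$, and a continuous map $Q\mapsto t(Q)$ on $\mathcal B$ with $\Pi_{t(Q)}=Q$. For all sufficiently large $g$, the continuous map
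\[
Q\longmapsto P+Q-\Pi^g_{t(Q)}
\]
sends $\mathcal B$ into itself. Brouwer's theorem provides a fixed point $Q$, and for $t=t(Q)$ we have $\Pi_t^g=P$.

Let $M$ be the double cover of this $M_t$ defined by the kernel of $\chi$. It is a closed oriented surface of genus $2g-1$, with negative curvature and entropy $h_t$. A primitive closed geodesic of $M_t$ with $\chi(\gamma)=1$ has two lifts of the same length. One with $\chi(\gamma)=-1$ is covered by a single geodesic of twice the length. The zeta function of $M$ is therefore $\zeta_\one\zeta_\chi$.

Finally, multiply all lengths in $M$ by $h_t$. The entropy becomes one, and the zeta function becomes
\[
\zeta(z)=\zeta_\one(h_tz)\,\zeta_\chi(h_tz).
\]
In $\Omega\supset\mathcal C$ it has no zeros, and its poles are the roots of $P$ with their multiplicities. \qed

\end{document}
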